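\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}
\newtheorem{Not}{Notation}
\theoremstyle{plain}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}

\newcommand{\announce}[2]{\medbreak\noindent{\bfseries #1.\enspace}{\slshape #2\par}\medbreak}
\newcommand{\pf}{\medskip\noindent{\bfseries Proof.\enspace}}
\newcommand{\pfof}[1]{\medskip\noindent{\bfseries Proof of #1.\enspace}}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Exp}{\mathbf E}

\begin{document}
\title{An Exponential Bound for Unknots among Random Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the probability that an equilateral or Gaussian random
polygon with $n$ edges is unknotted decays exponentially in $n$.  This
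has long been expected from simulations, but the known upper bound was
$\exp(-n^{\varepsilon})$.  More generally, it is exponentially unlikely
that the genus of the polygon is below $cn/\log n$.

The proof uses a local obstruction, here Krebes's, to embedding a tangle in the
unknot.  We apply it to the loops obtained by cutting a spanning disc
along parallel planes.  Many of these loops contain only a few pieces
of the polygon, so the obstruction remains usable however crowded the
polygon is.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

This article concerns the two standard models of an ideal ring
polymer.  Take $n$ independent steps in $\R^3$, all uniform on the unit
sphere or all standard normal, and condition their sum to be zero.  The
result is a knot $K_n$, called the {\em equilateral} or the {\em
Gaussian random polygon}.  Everything below applies to both models,
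which are described in Section~\ref{sec:walks}.

Frisch and Wasserman \cite{fw} and Delbr\"uck \cite{delbruck}
conjectured that a long ring polymer is very likely to be knotted.  For
self-avoiding polygons in the cubic lattice, Sumners and Whittington
\cite{sw} and Pippenger \cite{pippenger} proved that unknots are
exponentially rare.  The same is expected of $K_n$.  Simulations since
the 1980s indicate that the probability of the unknot falls off like
$e^{-n/N}$, with $N$ a few hundred, and exponential decay is routinely
assumed when data are fitted \cite{mw,km,moore,xiong}.  What has been
proved is the upper bound $\exp(-n^{\varepsilon})$ for some
$\varepsilon>0$, by Diao, Pippenger and Sumners \cite{dps} in the
Gaussian case and by Diao \cite{diao} in the equilateral case.  (These
theorems are sometimes quoted as giving exponential decay, but the
exponent in them is $n^{\varepsilon}$.)  We know of no later
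improvement.  See \cite{evenzohar} for a survey and \cite{cdssu} for
recent experiments on a related model.

We prove the expected exponential decay.  For a knot $K$, let $b(K)$
be the least first Betti number of a compact connected surface in
$\R^3$, orientable or not, with boundary $K$.  Thus $b(K)$ is at most
twice the genus of $K$, and it vanishes exactly when $K$ is unknotted.

\announce{Theorem \ref{Thm:main} (Version 2)}{There is a constant $c>0$
such that, for all large $n$, the probability that
$b(K_n)\le cn/\log n$ is at most $e^{-cn}$.}

An easy lower bound shows that the order of the exponent is correct.

\announce{Corollary \ref{Cor:unknot}}{For all large $n$,
$$2^{-n}\ \le\ \Prob(K_n\text{ is unknotted})\ \le\ e^{-cn}.$$
Every other fixed knot type also has probability at most $e^{-cn}$ once
$n$ is large enough.}

To certify knotting we use a theorem of Krebes \cite{krebes}.  If the
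determinants of the two closures of a $4$-tangle have a common factor,
then a closed curve meeting a cube in that tangle is knotted, whatever
it does outside the cube.  His basic example is the square tangle, and
a long random walk ties many copies of it.  The difficulty is that
other parts of the walk may pass through the cubes.  The proofs in
\cite{dps,diao} look for a knotted pattern which the rest of the
polygon avoids, and one cannot expect this to give an exponential
bound.  A walk stays in a ball of radius $n^{1/4}$ with probability
$\exp(-O(n^{1/2}))$, and then it has about $n^{1/4}$ edges per unit
volume.

We use the freedom outside the cube to discard most of the polygon.
Cut a spanning disc of an unknot along its arcs of intersection with a
family of parallel planes.  Each piece is bounded by an unknotted {\em
loop}, made of parts of the original knot and of arcs beside the
planes.  We have no control over these arcs, and Krebes's obstruction
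requires none.  So a square tangle on a loop must be disturbed {\em by
that same loop}.  Now divide the knot into arcs $A_0,\dots,A_M$, and
let $\deg\lambda$ be the number of these which meet the loop $\lambda$.

\announce{Lemma \ref{Lem:degree} (for a disc)}{Every set $\mathcal L$
of loops satisfies
$\sum_{\lambda\in\mathcal L}\deg\lambda\le M+2|\mathcal L|$.}

It follows that many loops have bounded degree.  On such a loop, a
single arc $A_j$ has to pass through several widely spaced tangles tied
by another arc $A_i$.  We then say that $A_j$ {\em tracks} $A_i$.  For
example, the boundary of a long thin ribbon is unknotted no matter how
many square tangles are tied in the ribbon, and each side tracks the
other.  Proposition~\ref{Prop:tracking} shows that some doubling of
this kind cannot be avoided.

For independent pieces of a random walk, tracking is improbable
(Section~\ref{sec:good}).  Moreover the pairs $(A_i,A_j)$ are joined by
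disjoint chords of the disc, so there are only exponentially many ways
to choose them (Section~\ref{sec:chords}).  A union bound then gives
the following statement about open walks, from which Version~2 is
deduced.

\announce{Theorem \ref{Thm:main} (Version 1)}{There is a constant $c>0$
such that, for all large $n$, the following holds outside an event of
probability at most $e^{-cn}$.  Every knot $K$ obtained by closing the
$n$-step random walk with an arc of length at most $cn$ has
$b(K)>cn/\log n$.}

A linear restriction on the closing arc is necessary, since a parallel
copy of the walk closes it into the boundary of a ribbon.

\section{Walks and Polygons}
\label{sec:walks}

Knots, arcs and surfaces in $\R^3$ are embedded and piecewise linear
unless we say otherwise.  Logarithms are natural.  The letter $C$
denotes constants which depend only on the model and may change from
line to line.

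Let $X_t$, $t\in\Z$, be independent copies of a vector $X$ which is
uniform on the unit sphere or standard normal.  Put $W_0=0$ and
$W_t-W_{t-1}=X_t$, and write $W[s,t]$ for the polygonal path through
$W_s,\dots,W_t$.  We use two properties of this walk.
\begin{itemize}
\item[(W1)] The law of $X$ is symmetric, its support contains the unit
sphere, and $\Exp\,e^{|X|}<\infty$.
\item[(W2)] For $t\ge4$ the vector $W_t$ has a continuous density $f_t$
with $f_t\le Ct^{-3/2}$.  For large $t$ we have
$f_t(0)\ge C^{-1}t^{-3/2}$.
\end{itemize}
Property (W2) follows from the local limit theorem
\cite[Thm.~19.1]{br}.  That theorem applies because the characteristic
function of $X$, which is $\sin|\xi|/|\xi|$ or $e^{-|\xi|^2/2}$, has an
integrable fourth power.

The polygon $K_n$ is $W[0,n]$ conditioned on $W_n=0$.  Its steps are
exchangeable, and almost surely it is embedded and has no horizontal
edge.  If an event $E$ depends only on the first $n-4$ steps, then for
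large $n$
\begin{equation}
\Prob(E\mid W_n=0)=\frac{\Exp\,[1_E\,f_4(-W_{n-4})]}{f_n(0)}
\le Cn^{3/2}\,\Prob(E).
\label{eq:bridge}
\end{equation}

\section{The Square Tangle}
\label{sec:square}

For a $4$-tangle $T$, let $n(T)$ and $d(T)$ be its numerator and
denominator closures.

\announce{Krebes's Theorem \cite[Thm.~1]{krebes}}{If a link $L$ meets a
ball in the $4$-tangle $T$, then $\gcd(\det n(T),\det d(T))$ divides
$\det L$.}

The {\em square tangle} is the sum of two columns of three half-twists
each, of opposite handedness.  It consists of two arcs.  Its closures
are a connected sum of two trefoils and the two-component unlink, with
determinants $9$ and $0$; see \cite[Ex.~1]{krebes}.

\begin{Def}
A curve $\gamma$ {\em meets the cube $J$ in a square tangle} if it
crosses $\partial J$ transversely at four points, interior to faces of
$J$ and not at vertices of $\gamma$, and $(J,\gamma\cap J)$ is
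homeomorphic as a pair to the square tangle in its ball.
\end{Def}

For a finite polygonal path, this property survives small
displacements of the vertices.

\begin{Lem}
No unknot meets a cube in a square tangle.
\label{Lem:obstruction}
\end{Lem}

\pf A homeomorphism between tame balls in $S^3$ extends over $S^3$.  So
Krebes's Theorem applies to any knot meeting a cube in a square tangle,
and shows that $9$ divides its determinant.  The unknot has determinant
$1$, which proves Lemma~\ref{Lem:obstruction}.

\begin{Lem}
For each $\eta>0$ there is an integer $r$ such that, with probability
at least $1-\eta$, the whole two-sided walk meets some cube $J$ in a
square tangle, where $J$ lies within distance $r$ of $W_0$ and both
arcs of the tangle lie in $W[0,r]$.
\label{Lem:pattern}
\end{Lem}

\pf Place a smooth copy of the square tangle in $[-1,1]^3$.  Join its
two arcs outside the cube, and lead the two remaining ends to infinity
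along opposite rays.  Enlarge the picture by a factor $\rho$ and
inscribe in the curve a polygonal path with unit edges.  If $\rho$ is
large then, after a small translation, this path meets
$J_0=[-\rho,\rho]^3$ in a square tangle.

Consider a random walk started at any point.  If its edge from time $t$
to time $t+1$ meets $J_0$, then its position at time $t$ is within
$2\rho+|X_{t+1}|$ of the origin.  For $t\ge4$, (W2) bounds the
probability of this by $Ct^{-3/2}\,\Exp(2\rho+|X|)^3$.  Choose $t_0$ so
that the sum of these bounds over $t\ge t_0$ is less than $1/8$.  Then
choose $d$ so that the first $t_0$ edges have total length at least $d$
with probability less than $1/8$.  A walk started at distance at least
$d$ from $J_0$ thus meets $J_0$ with probability less than $1/4$.

Truncate the inscribed path at vertices $y_-$ and $y_+$ on the two
rays, each at distance at least $d+1$ from $J_0$.  Let
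$x_1,\dots,x_\ell$ be the steps from $y_-$ to $y_+$.  By (W1), with
positive probability $X_1,\dots,X_\ell$ are so close to
$x_1,\dots,x_\ell$ that $y_-+W[0,\ell]$ meets $J_0$ in a square tangle
and ends within distance $1$ of $y_+$.  Given such steps, the parts of
$y_-+W$ before time $0$ and after time $\ell$ both miss $J_0$ with
probability at least $1/2$.  So the event that all of this happens has
positive probability.

The shift on independent steps is ergodic.  Hence there is almost
surely a first integer $\tau\ge0$ such that this event occurs for the
steps $(X_{\tau+t})_{t\in\Z}$.  The walk then meets the cube
$J=W_\tau-y_-+J_0$ in a square tangle contained in $W[\tau,\tau+\ell]$.
To obtain Lemma~\ref{Lem:pattern}, take $r$ so large that it exceeds
both $\tau+\ell$ and $|W_\tau|+|y_-|+2\rho$ with probability at least
$1-\eta$.

\section{Planes, Strips, and Loops}
\label{sec:loops}

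Let $K$ be a knot, divided into consecutive arcs $A_0,\dots,A_M$ with
$M\ge1$.  Let $S$ be a compact connected surface with boundary $K$ and
first Betti number $b=1-\chi(S)$.  Triangulate $S$ by flat triangles so
that the ends of the $A_i$ are vertices.

Given $R>1$, let $\Pi$ be the union of the horizontal planes at heights
$z_0+R\Z$, where $z_0$ is chosen so that $\Pi$ contains no vertex.  The
components of $\R^3\setminus\Pi$ will be called {\em slabs}.  Take
$0<\epsilon<1/2$ so small that the closed $\epsilon$-neighbourhood $N$
of $\Pi$ contains no vertex.  Then $S\cap N$ is a product
$(S\cap\Pi)\times[-\epsilon,\epsilon]$.  Its components are annuli in
the interior of $S$ and rectangles, which we call {\em strips}.  A
strip has two ends on $K$ and two sides on $\partial N$.

\begin{Def}
Let $S'$ be the closure of the complement of the strips in $S$.  (The
annuli are not removed.)  A {\em loop} is a component of $\partial S'$.
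It is a {\em disc loop} if it bounds a component of $S'$ which is a
disc.  The {\em degree} $\deg\lambda$ of a loop $\lambda$ is the number
of arcs $A_i$ which meet it.
\end{Def}

A disc loop is an unknot.  Every loop misses $\Pi$, and so lies in one
slab.  The part of a loop outside $N$ is contained in $K$, and every
subarc of $K$ which misses $N$ lies in a single loop.  Since the ends
of $A_i$ are outside $N$, a loop which meets $A_i$ shares an arc with
it.

We also need an abstract closed surface.  Take a disc $D$ with boundary
$K$ and attach the strips to it along their ends.  The boundary circles
of the resulting surface are the loops.  Cap each loop $\lambda$ with a
new disc $D_\lambda$, and call the closed connected surface so obtained
$\Sigma$.

\begin{Lem}
All but at most $b$ loops are disc loops, and $\chi(\Sigma)\ge2-b$.
\label{Lem:discs}
\end{Lem}

\pf Suppose that there are $a$ strips and $l$ loops, and that $l'$ of
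the loops are not disc loops.  Then $\chi(S')=1-b+a$ and
$\chi(\Sigma)=1-a+l$.  Every component of $S'$ has non-empty boundary,
so those which are not discs have Euler characteristic at most $0$.
Therefore $\chi(S')\le l-l'$, and
$$0\le l'\le l-\chi(S')=\chi(\Sigma)-2+b\le b.$$
Both assertions of Lemma~\ref{Lem:discs} can be read from this line.

\begin{Lem}
Every set $\mathcal L$ of loops satisfies
$$\sum_{\lambda\in\mathcal L}\deg\lambda\le M+2|\mathcal L|+2b.$$
\label{Lem:degree}
\end{Lem}

\pf We draw a graph in $\Sigma$.  Divide $D$ into sectors, one for each
$A_i$.  Put a vertex $v_i$ inside the $i$th sector and join it to a
vertex at the centre of $D$.  For each $\lambda\in\mathcal L$ put a
vertex at the centre of $D_\lambda$.  Whenever $\lambda$ meets $A_i$,
join this vertex to $v_i$ by one edge, passing through an interior
point of an arc which $\lambda$ shares with $A_i$.  Each sector and
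each $D_\lambda$ contains only a star, so the edges can be drawn
without crossings.

The graph is simple and bipartite, with the $v_i$ forming one class.
It has $V=M+2+|\mathcal L|\ge3$ vertices and
$M+1+\sum_{\lambda\in\mathcal L}\deg\lambda$ edges.  By Euler's
formula, such a graph in $\Sigma$ has at most $2V-2\chi(\Sigma)$ edges.
By Lemma~\ref{Lem:discs} this is at most $2M+2|\mathcal L|+2b$, and
Lemma~\ref{Lem:degree} is proved.

\section{Counting Chords}
\label{sec:chords}

A {\em chord} of a surface is a properly embedded arc.

\begin{Def}
Let $Q$ be a set of ordered pairs of distinct elements of
$\{1,\dots,M\}$.  We call $Q$ {\em $b$-drawable} if there is a compact
connected surface, with first Betti number at most $b$ and with one
boundary circle divided into consecutive arcs $A_0,\dots,A_M$, which
contains pairwise disjoint chords, one from the interior of $A_i$ to
the interior of $A_j$ for each $(i,j)\in Q$.
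\end{Def}

Subsets of $b$-drawable sets are $b$-drawable.

\begin{Lem}
For $1\le p\le M$, the number of $b$-drawable sets with $p$ elements is
at most $2^{6M}(2M)^{2b}$.
\label{Lem:chords}
\end{Lem}

\pf Number the $2p$ ends of the chords in order along the boundary,
starting from $A_0$.  There are at most
$\binom{2p+M-1}{2p}\le2^{3M}$ ways to distribute them among
$A_1,\dots,A_M$.  Once the ends are paired, there are at most $2^M$
ways to direct the chords.  It remains to show that there are at most
$2^{2M}(2M)^{2b}$ pairings.

Choose a maximal family of the chords such that cutting along all of
them leaves a connected surface $F$.  Each cut raises the Euler
characteristic by $1$, and $\chi(F)\le1$, so the family has at most $b$
members.  For each member record its ends $x<y$, and record whether the
cut joins the boundary just before $x$ to the boundary just before $y$
or just after $y$.  The number of possible records for the family is at
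most
$$\left(1+2\binom{2p}{2}\right)^b\le(2M)^{2b}.$$
The record determines which of the remaining ends lie together on a
boundary circle of $F$, and in what cyclic order.  Give each such
circle a base point and a direction by a fixed rule.

By maximality, each remaining chord separates $F$.  Its ends therefore
lie on the same boundary circle, and the two arcs into which they
divide that circle lie on different sides of the chord.  As the chords
are disjoint, the remaining ends on each circle are paired without
interlacing.  Like a string of parentheses, such a pairing is
determined by saying which ends come before their partners.  This gives
at most $2^{2M}$ possibilities, as required for Lemma~\ref{Lem:chords}.

\section{Good Segments}
\label{sec:good}

Let $m$ be a large integer.  A {\em segment} is a polygonal path $A$
with $m$ steps, parametrized by the time interval $[0,m]$.  A {\em
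random segment} is a translate of $W[0,m]$.

\begin{Not}
Put
$$g=\lfloor m^{0.8}\rfloor,\qquad h=m^{0.42},\qquad R=m^{0.46}.$$
We assume that $70g<\lfloor m/4\rfloor$ and $h>1+\log m$.  For
$w=1,2,3$, the $w$th {\em window} of $A$ is the part between times
$w\lfloor m/4\rfloor$ and $w\lfloor m/4\rfloor+70g$.  The {\em sites}
of this window are the $70$ vertices at times
$w\lfloor m/4\rfloor+ag$, $0\le a<70$.  The {\em ball} of a site is the
closed ball of radius $\log m$ centred there.
\end{Not}

There are $210$ sites in all, and any two are at least $g$ steps apart.

\begin{Def}
The segment $A$ is {\em good} if it satisfies three conditions.
\begin{itemize}
\item[(G1)] The ball of each site contains a cube which $A$ meets in a
square tangle, with both arcs of the tangle in the window of that site.
\item[(G2)] Each window stays within distance $h$ of its initial point.
\item[(G3)] For any two windows, the difference $z$ between the heights
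of their initial points satisfies $|z|>R$ and
$\operatorname{dist}(z,R\Z)>4h$.
\end{itemize}
An arc $\gamma$ {\em tracks} $A$ if some translate of $\gamma$ meets
the balls of at least seven sites of $A$.  An arc is {\em short} if its
length is at most $m\log m$, and {\em long} otherwise.
\end{Def}

None of these properties changes when $A$ or $\gamma$ is translated.
They depend only on the steps, and this will be our source of
independence.

\begin{Lem}
Let $A$ be good, and let $\Pi$ be the union of the horizontal planes at
heights $z_0+R\Z$, for any $z_0$.  Then $A$ has two windows which lie
in different slabs and which, together with the balls of their sites,
are at distance greater than $1$ from $\Pi$.
\label{Lem:windows}
\end{Lem}

\pf By (G3), at most one window has its initial point within $2h$ of
$\Pi$.  Take two others.  By (G2), they and the balls of their sites
are at distance greater than $h-\log m>1$ from $\Pi$.  Their initial
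heights differ by more than $R$, so their slabs are different.  These
are the windows required by Lemma~\ref{Lem:windows}.

\begin{Lem}
There are numbers $\delta_m$, tending to $0$ as $m\to\infty$, such that
a random segment $A$ satisfies
\begin{itemize}
\item[i)] $\Prob(A\text{ is not good})\le\delta_m$;
\item[ii)] $\Prob(\gamma\text{ tracks }A)\le\delta_m$ for every fixed
short arc $\gamma$.
\end{itemize}
\label{Lem:small}
\end{Lem}

\pf Part i): Regard $A$ as part of the two-sided walk and apply
Lemma~\ref{Lem:pattern} at each site.  Once $\log m\ge r$ and $g\ge r$,
condition (G1) fails with probability at most $210\eta$.  Here $\eta$
is arbitrary.

By Kolmogorov's maximal inequality in each coordinate, (G2) fails with
probability at most $Cg/h^2\le Cm^{-0.04}$.

The displacement between the initial points of two windows is a sum of
between $\lfloor m/4\rfloor$ and $m$ steps.  For $\Lambda\ge1$ it lies
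outside $[-\Lambda\sqrt m,\Lambda\sqrt m]^3$ with probability at most
$C\Lambda^{-2}$.  The heights forbidden by (G3) account for a fraction
at most $C(R/\sqrt m+h/R)\le Cm^{-0.04}$ of this cube.  By (W2),
condition (G3) thus fails with probability at most
$C\Lambda^{-2}+C\Lambda^3m^{-0.04}$.  Let $m$ and then $\Lambda$ tend
to infinity.

Part ii): Choose a set $\Gamma$ of at most $2m\log m$ points such that
every point of $\gamma$ is within distance $1$ of $\Gamma$.  Suppose
that a translate of $\gamma$ meets the balls of the sites at times
$s_1<\dots<s_7$.  Then there are $y_1,\dots,y_7\in\Gamma$ with
$$\bigl|(W_{s_{a+1}}-W_{s_a})-(y_{a+1}-y_a)\bigr|\le2+2\log m
\qquad(a=1,\dots,6).$$
These six increments of the walk are independent, and each has at
least $g$ steps.  For fixed times and fixed points, (W2) bounds the
probability of each inequality by $Cm^{-6/5}\log^3m$.  Hence
\begin{align*}
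\Prob(\gamma\text{ tracks }A)
&\le210^7(2m\log m)^7\bigl(Cm^{-6/5}\log^3m\bigr)^6\\
&\le Cm^{-1/5}\log^{25}m.
\end{align*}
This tends to $0$ uniformly in $\gamma$, which finishes
Lemma~\ref{Lem:small}.

\section{The Tracking Condition}
\label{sec:tracking}

We can now state the obstruction on which the theorem rests.  It
involves no probability.

\begin{Prop}
Let $M\ge100$.  Let $K$ be a knot divided into consecutive arcs
$A_0,\dots,A_M$, where $A_1,\dots,A_M$ are segments.  Suppose that
\begin{itemize}
\item[a)] at least $0.9M$ of the segments are good;
\item[b)] $A_0$ and the long segments have total length at most $M/100$;
\item[c)] $b(K)\le M/100$.
\end{itemize}
Then there is a $b(K)$-drawable set $Q$ of $\lceil M/32\rceil$ pairs
such that
\begin{itemize}
\item[i)] the first entries of the pairs are distinct, and none of them
occurs as a second entry;
\item[ii)] for each $(i,j)\in Q$, the segment $A_j$ is short and tracks
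$A_i$.
\end{itemize}
\label{Prop:tracking}
\end{Prop}

\pf Choose a spanning surface $S$ with first Betti number $b=b(K)$, and
form the loops of Section~\ref{sec:loops} with $R=m^{0.46}$.  For each
good segment $A_i$ fix two windows as in Lemma~\ref{Lem:windows}.  Each
of them misses $N$ and so lies in a loop.  The two loops are distinct
because they are in different slabs.  We say that $i$ {\em owns} them.

Let $\mathcal L$ be the set of loops with at least one owner.  By a),
their degrees add up to at least $1.8M$.  Lemma~\ref{Lem:degree} and c)
give
$$|\mathcal L|\ge0.4M-b\ge0.39M.$$
We discard three kinds of loops from $\mathcal L$.

First, discard those which are not disc loops.  By
Lemma~\ref{Lem:discs} there are at most $0.01M$.

Second, discard those of degree at least $13$.  If there are $k$ of
them, then Lemma~\ref{Lem:degree} applied to these loops alone gives
$13k\le M+2k+2b$.  Thus $k\le1.02M/11<0.1M$.

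Third, discard every loop containing a point which is at distance
greater than $1$ from $\Pi$ and belongs to $A_0$ or to a long segment.
To pass along $K$ between such points on different loops one must enter
$N$, and so travel a distance at least $1$.  An arc of length $x$
therefore accounts for at most $x+1$ loops.  For a long segment
$x+1\le2x$, so by b) we discard at most $0.02M+1\le0.03M$ loops.

At least $M/4$ loops remain.  Assign one owner to each.  No index owns
more than two loops, so we may keep at least $M/8$ loops whose assigned
owners are distinct.

Let $\lambda$ be one of these, with owner $i$.  It contains one of the
two chosen windows of $A_i$.  For a site of that window, let $J$ be the
cube given by (G1).  The square tangle $A_i\cap J$ lies in the window,
and hence in $\lambda$.  But $\lambda$ is an unknot, so by
Lemma~\ref{Lem:obstruction} the set $\lambda\cap J$ contains a point
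not on $A_i$.  This point is at distance greater than $1$ from $\Pi$,
and so lies on $K$.  It therefore belongs to some $A_j$ with $j\ne i$.
Since $\lambda$ is not of the third kind, $j\ne0$ and $A_j$ is short.

This reasoning applies to all $70$ sites of the window, while at most
$11$ arcs other than $A_i$ meet $\lambda$.  As $70>6\cdot11$, one index
$j$ occurs for at least seven sites.  For this index $A_j$ tracks
$A_i$.

Join the interior of $A_i$ to the interior of $A_j$ by a chord of $S$
lying in the disc of $S'$ bounded by $\lambda$.  Different loops give
disjoint chords.  We have thus found a $b$-drawable set of at least
$M/8$ pairs, with distinct first entries, which satisfies ii).

Finally, for a uniformly random subset $U$ of $\{1,\dots,M\}$, a given
pair $(i,j)$ has $i\in U$ and $j\notin U$ with probability $1/4$.  So
for some $U$ at least $M/32$ of our pairs have this property.  Any
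$\lceil M/32\rceil$ of them form the set $Q$ of
Proposition~\ref{Prop:tracking}.

\section{The Exponential Bound}
\label{sec:bound}

\begin{Thm}
There is a constant $c>0$ such that the following hold for all large
$n$.

\noindent{\bf Version 1.}\quad Outside an event of probability at most
$e^{-cn}$, every knot $K$ obtained by closing $W[0,n]$ with an arc of
length at most $cn$ satisfies $b(K)>cn/\log n$.

\noindent{\bf Version 2.}\quad
$\Prob\bigl(b(K_n)\le cn/\log n\bigr)\le e^{-cn}$.
\label{Thm:main}
\end{Thm}

\begin{Cor}
For all large $n$,
$$2^{-n}\ \le\ \Prob(K_n\text{ is unknotted})\ \le\ e^{-cn}.$$
Every other fixed knot type also has probability at most $e^{-cn}$ once
$n$ is large enough.
\label{Cor:unknot}
\end{Cor}

\pfof{Theorem \ref{Thm:main}} Version 1: Put $\kappa=\Exp\,e^{|X|}$.
For a random segment of length $x$, let $Y=x$ if the segment is long
and $Y=0$ otherwise.  Then
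$$\Exp\,e^{Y/2}\le1+e^{-(m\log m)/2}\,\Exp\,e^{x}
=1+(\kappa/\sqrt m)^m.$$
By this and Lemma~\ref{Lem:small}, we may fix $m$, independently of
$n$, so that
$$\delta_m\le e^{-192}\qquad\text{and}\qquad
\Exp\,e^{Y/2}\le e^{1/1000}.$$
Put $M=\lfloor n/m\rfloor$ and $\beta=M/(100\log(2M))$.  For
$1\le i\le M$ let $A_i=W[(i-1)m,im]$.  These segments have independent
steps.  Consider four events.

\begin{itemize}
\item[$E_1$:] More than $0.1M$ of the segments are not good.  We have
$$\Prob(E_1)\le2^M\delta_m^{M/10}\le e^{-M}.$$

\item[$E_2$:] The long segments have total length greater than $M/200$.
Markov's inequality gives
$$\Prob(E_2)\le e^{M/1000-M/400}\le e^{-M/1000}.$$

\item[$E_3$:] The remainder $W[Mm,n]$ has length greater than $M/400$.
Markov's inequality gives $\Prob(E_3)\le\kappa^me^{-M/400}$.

\item[$E_4$:] Some $\beta$-drawable set $Q$ of $\lceil M/32\rceil$ pairs
satisfies i) and ii) of Proposition~\ref{Prop:tracking}.
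\end{itemize}

To estimate $\Prob(E_4)$, fix a set $Q$ satisfying i).  Condition on
the steps of all segments whose indices are not first entries.  For
every $(i,j)\in Q$ this fixes $A_j$ up to translation.  The events
``$A_j$ is short and tracks $A_i$'' now depend on the steps of distinct
segments $A_i$, so they are conditionally independent.  By
Lemma~\ref{Lem:small} ii), each has conditional probability at most
$\delta_m$.  Summing over $Q$ with Lemma~\ref{Lem:chords}, we find
$$\Prob(E_4)\le2^{6M}(2M)^{2\beta}\delta_m^{M/32}
\le2^{6M}e^{M/50}e^{-6M}\le e^{-M}.$$

Suppose that none of the four events occurs, and let $K$ be a knot
obtained by closing the walk with an arc of length at most $M/400$.
Let $A_0$ be the union of this arc and $W[Mm,n]$.  Then hypotheses a)
and b) of Proposition~\ref{Prop:tracking} hold.  If $b(K)\le\beta$,
then c) holds as well, and the proposition shows that $E_4$ occurs.
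Hence $b(K)>\beta$.

For large $n$ we have $n/(2m)\le M\le n/2$, so that
$M/400\ge n/(800m)$ and $\beta\ge n/(200m\log n)$.  Also the four
probabilities add up to at most $e^{-M/2000}$.  Version~1 therefore
holds with the constant $c_1=1/(4000m)$.

Version 2: The polygon $K_n$ consists of its first $n-4$ edges, closed
by its last four.  Apply Version~1 with $n-4$ steps.  By
(\ref{eq:bridge}), the first $n-4$ steps of $K_n$ lie in the
exceptional event with probability at most $Cn^{3/2}e^{-c_1(n-4)}$.
The last four steps have the same law as the first four.  So by
(\ref{eq:bridge}) and Markov's inequality, their total length exceeds
$c_1(n-4)$ with probability at most $Cn^{3/2}\kappa^4e^{-c_1(n-4)}$.
Outside these two events, $b(K_n)>c_1(n-4)/\log(n-4)$.  Both versions
of Theorem~\ref{Thm:main} now hold with $c=c_1/2$.

\pfof{Corollary \ref{Cor:unknot}} A fixed knot type $K$ has
$b(K)\le cn/\log n$ for large $n$, so the upper bounds follow from
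Version~2.

For the lower bound, condition on the number $u$ of upward steps of
$K_n$.  By exchangeability, these are the first $u$ steps with
probability $\binom nu^{-1}\ge2^{-n}$.  In that case the height has
just one local maximum and one local minimum on $K_n$.  Each horizontal
plane between them meets $K_n$ in two points, and the straight lines
between these pairs of points sweep out a spanning disc.  So $K_n$ is
unknotted, and Corollary~\ref{Cor:unknot} is proved.

\section{Generalizations and Further Questions}
\label{sec:question}

The proof of Version~1 used only (W1) and (W2), so it applies to every
step law with those properties.  The square tangle may be replaced by
any tangle of two arcs whose closures have determinants with a common
factor.  A single knotted arc, the pattern used in the earlier work,
would also serve.  What the proof needs from the obstruction is that it
holds for every way of completing the curve outside the cube.

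An exponential bound survives conditioning on events which are
themselves very rare.  Given any event of probability at least
$e^{-cn/2}$, the polygon $K_n$ is unknotted with conditional
probability at most $e^{-cn/2}$.

We have determined $-\log\Prob(K_n\text{ is unknotted})$ only up to a
constant factor, and our $c$ is far smaller than the rate seen in
simulations.  We have not shown that this quantity divided by $n$
converges, and we say nothing about the power-law corrections studied
in \cite{xiong}.

Can the factor $\log n$ be removed from Theorem~\ref{Thm:main}?  It
enters only through Lemma~\ref{Lem:chords}, where the ends of the
non-separating chords have to be recorded.

Finally, we used the determinants of the loops and never that of $K_n$
itself.  Is the probability that $K_n$ has determinant $1$ also
exponentially small?

\section{Acknowledgments}

The tangle obstruction and the square tangle example are due to Krebes
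\cite{krebes}.  Proving random knotting by means of a repeated local
pattern goes back to \cite{sw,pippenger}, and to \cite{dps,diao} for
the present models; Lemma~\ref{Lem:pattern} is a simple statement of
that kind.  Cutting a spanning surface along level planes is a standard
device in knot theory, used for instance in Gabai's thin position
\cite{gabai}.  Lemma~\ref{Lem:chords} is a crude form of the
enumeration of chord diagrams by genus, for which see \cite{wl}.  The
picture of an unentangled ring among obstacles as a doubled tree is
familiar in polymer physics \cite{kn}.

\end{document}
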